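\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{An effective Ratner theorem for $SL_2(\R)\ltimes V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finite dimensional representation of $SL_2(\R)$ without trivial constituents. We prove Ratner's equidistribution theorem, with a polynomial error term, for horocycles on
$$
\big(SL_2(\Z)\ltimes V(\Z)\big)\backslash \big(SL_2(\R)\ltimes V\big),
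$$
where the weights and multiplicities in $V$ are arbitrary. We deduce a polynomial rate for nonlinear horocycle sections in every symmetric power, and the bound $O(N^{-1/2-\delta})$ for the gaps in the sequence $n^{3/2}$ modulo one, $n\leq N$. The main step is a Weyl inequality for polynomial phases on $SL_2(\Z)$. Its proof is elementary. A variance estimate allows us to assume that one matrix entry has many prime factors of a prescribed size, and the Chinese remainder theorem then provides the shifts needed for differencing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected Lie group and $\Gamma$ a lattice in $G$. Ratner \cite{R} proved that every orbit of a unipotent one-parameter subgroup on $\Gamma\backslash G$ is equidistributed in a homogeneous subspace, and Shah \cite{Sh} deduced the analogue for expanding translates of a piece of an orbit. These theorems give no rate, and it is a basic problem to supply a polynomial one. For $G=SL_2(\R)$ this was done by Sarnak \cite{Sa}, Burger \cite{Bu}, Flaminio and Forni \cite{FF} and Str\"ombergsson \cite{S13}, and for nilpotent groups by Green and Tao \cite{GT}. Several semisimple groups were treated by Lindenstrauss, Mohammadi, Wang and Yang \cite{LMW}, \cite{Y}, \cite{LMY}. Lin \cite{Lin} extended their method to certain pairs $H\subset G$ in which the Lie algebra of $H$ has an irreducible complement.

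Between the nilpotent and the semisimple groups lie the semidirect products. Let $V_k$ be the space of real binary forms of degree $k$, on which $SL_2(\R)$ acts by $(gp)(w)=p(g^{-1}w)$, and let $V_k(\Z)$ be the lattice of forms with integer coefficients. For integers $k_1,\dots,k_J\geq 1$ put
$$
V=V_{k_1}\oplus\cdots\oplus V_{k_J},\qquad G=SL_2(\R)\ltimes V,\qquad \Gamma=SL_2(\Z)\ltimes V(\Z),
$$
with the group law $(g,\xi)(g',\xi')=(gg',\xi+g\xi')$. A function on $X=\Gamma\backslash G$ is a function $f(g,\xi)$ on $SL_2(\R)\times V/V(\Z)$ such that $f(\gamma g,\gamma\xi)=f(g,\xi)$ for $\gamma\in SL_2(\Z)$. We give $X$ its invariant probability measure and the distance induced by a left invariant Riemannian metric on $G$. We call $f$ a \emph{test function} if $|f|\leq 1$ and $f$ is $1$-Lipschitz. Write
$$
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(T)=\begin{pmatrix}T^{-1}&0\\0&T\end{pmatrix}.
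$$

For $V=V_1$, Str\"ombergsson \cite{S15} used Weil's bound for Kloosterman sums to prove
\begin{equation}\label{str}
\int_0^1 f(u(x)a(T),\xi)\dd x=\int_X f+O_{f,\xi,\varepsilon}(T^{-1/2+\varepsilon})
\end{equation}
for $f\in C_c^\infty(X)$ and almost all $\xi$, together with a Diophantine error term for every $\xi$. The case $V=V_1\oplus\cdots\oplus V_1$ was treated by Str\"ombergsson and Vishe \cite{SV} for special $\xi$, and by Str\"ombergsson, S\"odergren and Vishe \cite{SSV} in general, using the delta method. Kim \cite{K} treated $SL_d(\R)\ltimes\R^d$. For random walks on the torus in place of horocycles, see \cite{BFLM} and \cite{HS}.

In \cite{S15}, \cite{SV} and \cite{SSV} the Fourier expansion in $\xi$ leads to sums over $SL_2(\Z)$ whose phase is linear in the matrix entries. A constituent $V_k$ gives a phase of degree $k$, and as far as we know no effective result has been available for general $V$. We prove one for all $V$. Below, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to the nearest integer point.

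\begin{theorem}\label{t1}
There is a constant $C=C(V)$ with the following property. Let $R\geq 2$, $T\geq 1$, $g\in SL_2(\R)$ with $|g|\leq R$, and $\xi=(\xi_1,\dots,\xi_J)\in V$. Then at least one of the following holds.

{\rm (i)} For every test function $f$,
$$
\left|\int_0^1 f(gu(x)a(T),\xi)\dd x-\int_X f\right|\leq \frac1R.
$$

{\rm (ii)} There are $k\in\{k_1,\dots,k_J\}$ and integers $m_i$, indexed by the $i$ with $k_i=k$ and not all zero, such that
$$
|m_i|\leq R^C,\qquad \Big\|\sum_{k_i=k}m_i\xi_i\Big\|\leq R^CT^{-k}.
$$
\end{theorem}

\begin{remark}
Theorem \ref{t1} also covers long pieces of individual orbits. For any $g$, write $ga(T)^{-1}=\gamma^{-1}g_0$ with $\gamma\in SL_2(\Z)$ and $|g_0|$ minimal. Then
$$
\frac1{T^2}\int_0^{T^2}f(gu(t),\xi)\dd t=\int_0^1 f(g_0u(x)a(T),\gamma\xi)\dd x.
$$
So the left side is within $1/R$ of $\int_X f$ unless $\gamma\xi$ satisfies (ii) or $|g_0|>R$. The last alternative is the usual obstruction coming from closed horocycles in $SL_2(\Z)\backslash SL_2(\R)$.
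\end{remark}

\begin{remark}
The scale $T^{-k}$ in (ii) is the correct one. If $\|\sum m_i\xi_i\|\leq\varepsilon T^{-k}$, then the image of the curve under $(h,\zeta)\mapsto(h,\sum m_i\zeta_i)$ stays within $O(\varepsilon|g|^k)$ of the zero section. On the other hand, suppose that $\|\sum_{k_i=k}m_i\xi_i\|\gg|m|^{-A}$ for all $k$ and all $m\neq0$. Then the error in (i) is $O_{g,\xi}(T^{-\delta})$ with $\delta=\delta(V,A)>0$. This applies to almost every $\xi$. By Liouville's inequality it also applies to every algebraic $\xi$ which satisfies no nontrivial relation $\sum_{k_i=k} m_i\xi_i\in V_k(\Z)$.
\end{remark}

One may also let $\xi$ depend on $x$. Identify $p\in V_k$ with the polynomial $p(t,1)$. For $\psi\in C^{k+1}[0,1]$, let $\xi_\psi(x)\in V_k$ be the Taylor polynomial of $\psi$ of order $k$ at $x$. For $k=1$ and quadratic $\psi$, this is the nonlinear section which Elkies and McMullen \cite{EM} used to find the gap distribution of $\sqrt n$ modulo one. Its equidistribution was made effective by Browning and Vinogradov \cite{BV}, and Vinogradov \cite{V} treated other sections with $k=1$. We obtain a polynomial rate for all $k$.

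\begin{theorem}\label{t2}
Let $V=V_k$ and suppose that $A^{-1}\leq|\psi^{(k+1)}|\leq A$ on $[0,1]$. There is $\delta=\delta(k)>0$ such that for every test function $f$ and $T\geq1$,
$$
\int_0^1 f\big(u(x)a(T),\xi_\psi(x)\big)\dd x=\int_X f+O_{k,A}(T^{-\delta}).
$$
\end{theorem}

The case where $k=2$ and $\psi$ is cubic underlies Elkies' algorithm \cite{E} for small values of $|x^3-y^2|$. The results announced there show that, for rational $\kappa>0$, the gaps between the points $\sqrt{\kappa n^3}$ modulo one, $n\leq N$, are $O_\kappa(N^{-1/2})$. Theorem \ref{t2} goes below this scale.

\begin{corollary}\label{c1}
There is an absolute constant $\delta'>0$ such that for every rational $\kappa>0$ and every real $\eta$,
$$
\min_{1\leq n\leq N}\big\|\sqrt{\kappa n^3}+\eta\big\|\ll_\kappa N^{-1/2-\delta'}.
$$
\end{corollary}

\begin{remark}
Our exponents are computable but small, and for $V=V_1$ they do not compete with \eqref{str}. For irreducible $V$ the pair $SL_2(\R)\subset G$ has an irreducible complement, as in \cite{Lin}, so the point of Theorem \ref{t1} is that arbitrary weights and multiplicities are allowed. We do not treat long orbits of unipotent subgroups of $G$ which are not conjugate to $\{u(x)\}$.
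\end{remark}

\medskip
\noindent
{\bf Notation.}
We write $e(x)=e^{2\pi ix}$, and $\E$ denotes an average. The entries of a $2\times2$ matrix are $\mat abcd$, and $\gamma$ always runs over $SL_2(\Z)$. Implied constants, including those in exponents such as $R^{O(1)}$, may depend on $V$ or on the degree $k$.

\section{Sketch of the proof}

Expanding $f$ into a Fourier series in $\xi$ and unfolding, we are led to sums
$$
\sum_{|\gamma|\ll T}e(P(\gamma)),
$$
where $P$ is a real polynomial of some degree $k$. There are about $T^2$ terms, and any power saving is enough. Weyl differencing cannot be applied directly, because a typical $\gamma$ lies on no long arithmetic progression of matrices of the same size.

Suppose, however, that $c=qL$, where $L=\ell_1\cdots\ell_{2k}$ is a product of distinct primes of size $\Lambda$ which do not divide $q$. By the Chinese remainder theorem, the set of points $(a/c,d/c)$ with $ad\equiv1\pmod c$ is a sumset, with one summand for $q$ and one for each $\ell_i$. After we substitute $b=(ad-1)/c$, the phase is a polynomial in $(a/c,d/c)$ with leading term $\theta c^k(a/c)^k(d/c)^k$, where $\theta$ is the coefficient of $b^k$ in $P$. Differencing once along each prime leaves the phase $\theta sq^k$ with an integer $s\ll\Lambda^{O(1)}$. This integer vanishes with probability $O(1/\Lambda)$. The sum over $q$ is now an ordinary Weyl sum, and it is small unless $\theta$ is close to a rational number.

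To create such a factorization, we replace $\gamma$ by $\mat10r1\gamma$ with $1\leq r\leq D$, which replaces $c$ by $ra+c$. These $D$ numbers are pairwise independent modulo large primes. Hence almost every $\gamma$ has about the same number of pairs $(r,L)$ with $L\mid ra+c$, provided that $D$ is much larger than $(\log\Lambda)^{2k}$. We can therefore insert this divisibility condition at a cost of $D^{O(1)}$, while $\Lambda$ may be any fixed power of $D$.

Choosing the moduli freely at the price of a small mean square error is the idea of Jutila's circle method \cite{J}. Munshi used it to obtain factorable moduli \cite{M1}, and he inserted a redundant divisibility condition to lower conductors in \cite{M2}. Differencing along factors of a modulus goes back to Heath-Brown \cite{HB}, and our variance estimate is modelled on that of Tur\'an \cite{T}.

\section{Proof of Theorem 1}

We call a function $W$ on the real $2\times2$ matrices \emph{$R$-admissible} if $|W|\leq1$, $W$ is $R$-Lipschitz, and $W(Z)=0$ for $|Z|>R$. For a real polynomial $P$ in the four entries put
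$$
\mathscr S(W,P)=\sum_{\gamma}W\Big(\frac{\gamma}{T}\Big)e(P(\gamma)).
$$

\begin{lemma}\label{l1}
There is $C_0=C_0(V)$ with the following property. Suppose that $|g|\leq R$, $T\geq R^{C_0}$, and that {\rm (i)} fails. Then there are an $R^{O(1)}$-admissible $W$ and a linear form $\mu\neq0$ on $V$, with integer coefficients of size at most $R^{O(1)}$, such that
$$
\Big|\sum_\gamma W\Big(\frac{\gamma}{T}\Big)e\big(\mu(\gamma\xi)\big)\Big|\geq R^{-O(1)}T^2.
$$
\end{lemma}

We prove Lemma \ref{l1} in Section 4. The main estimate is the following form of Weyl's inequality.

\begin{proposition}\label{p1}
Let $k\geq1$, $R\geq2$ and $T\geq1$. Let $P$ have degree at most $k$, and let $P_k$ be its homogeneous part of degree $k$. Suppose that $W$ is $R$-admissible and $|\mathscr S(W,P)|\geq T^2/R$. Then there is an integer $1\leq s\leq R^{O(1)}$ such that every coefficient of the polynomial
$$
sP_k(vw^{t}),\qquad v,w\in\R^2,
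$$
is within $R^{O(1)}T^{-k}$ of an integer.
\end{proposition}

We first deduce Theorem \ref{t1}. If $T<R^{C_0}$, then (ii) holds trivially for a suitable $C$. Otherwise suppose that (i) fails, and take $\mu=(\mu_1,\dots,\mu_J)$ from Lemma \ref{l1}. Let $k$ be the largest $k_i$ with $\mu_i\neq0$. Writing $Z^\iota=\mat d{-b}{-c}a$, we have $\mu(\gamma\xi)=P(\gamma)$, where
$$
P(Z)=\sum_i\mu_i(\xi_i\circ Z^\iota)
$$
has degree at most $k$. If $Z=vw^t$, then $Z^\iota=w'(v')^{t}$ with $v'=(v_2,-v_1)^t$ and $w'=(w_2,-w_1)^t$. Hence
$$
P_k(vw^t)=\sum_{k_i=k}\mu_i^*(v')\,\xi_i(w'),
$$
where $\mu_i^*(v')$ is the value of $\mu_i$ at the binary form $z\mapsto(v'\cdot z)^k$. Each $\mu_i^*$ is a binary form with integer coefficients of size at most $R^{O(1)}$, and $\mu_i^*\neq0$ if $\mu_i\neq0$. Choose a monomial in $v'$ whose coefficients $n_i$ in these forms are not all zero. Proposition \ref{p1} gives $\|s\sum n_i\xi_i\|\leq R^{O(1)}T^{-k}$, which is (ii) with $m_i=sn_i$.

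The rest of this section proves Proposition \ref{p1}. We may assume that $T$ exceeds any fixed power of $R$, since otherwise we can take $s=1$.

\subsection{Inserting a divisibility condition}

Call $W$ \emph{$M$-tame} if it is $M$-admissible and vanishes when $\max(|a|,|c|)<1/M$. The first column of $\gamma$ determines the second up to an integer multiple of the first. So for an $M$-tame $W$ with $M\geq 2$,
\begin{equation}\label{col}
\#\{\gamma \text{ with a given first column}:\ W(\gamma/T)\neq0\}\leq 3M^2.
\end{equation}
For the same reason, if $0<\varepsilon\leq 1$, then the number of $\gamma$ with $|\gamma|\leq RT$ and $\max(|a|,|c|)\leq2\varepsilon T$ is
$$
\ll\sum_{0<\max(|a|,|c|)\leq2\varepsilon T}\frac{RT}{\max(|a|,|c|)}\ll\varepsilon RT^2.
$$
Take $\varepsilon$ to be a small constant times $R^{-2}$, and multiply $W$ by a Lipschitz cutoff in $\max(|a|,|c|)$. We may then assume that $W$ is $R_1$-tame, where $R\leq R_1\leq R^{O(1)}$, and that $|\mathscr S(W,P)|\geq T^2/(2R)$.

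For $\Lambda\geq2$, let $\mathcal L=\mathcal L(\Lambda)$ be the set of products $L=\ell_1\cdots\ell_{2k}$, where $\ell_i$ is a prime in $(2^{i-1}\Lambda,2^i\Lambda]$. Chebyshev's estimates give
\begin{equation}\label{rho}
\rho:=\sum_{L\in\mathcal L}\frac1L\gg(\log\Lambda)^{-2k}.
\end{equation}
For a positive integer $D$ put
$$
\omega(a,c)=\frac1{D\rho}\,\#\{(r,L):\ 1\leq r\leq D,\ L\in\mathcal L,\ L\mid ra+c\}.
$$

\begin{lemma}\label{l2}
If $D\leq\Lambda$ and $Y\geq1$, then
$$
\sum_{|a|,|c|\leq Y}|\omega(a,c)-1|^2\ll\frac{Y^2}{D\rho}+\Lambda^{O(1)}Y.
$$
\end{lemma}

\subsection{Factorable moduli}

Let $\mathscr S_L(W,P)$ be the part of $\mathscr S(W,P)$ in which $L\mid c$.

\begin{lemma}\label{l3}
There is $B=B(k)\geq1$ with the following property. Let $M\geq2$, $\Lambda=M^B$ and $L\in\mathcal L(\Lambda)$. Let $W$ be $M$-tame, let $P$ have degree at most $k$, and let $\theta$ be the coefficient of $b^k$ in $P$. If
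$$
|\mathscr S_L(W,P)|\geq\frac{T^2}{ML},
$$
then $\|s\theta\|\leq M^{O(1)}T^{-k}$ for some integer $1\leq s\leq M^{O(1)}$.
\end{lemma}

Lemmas \ref{l2} and \ref{l3} are proved in Sections 5 and 6. We apply them with
$$
D=\lceil R_1^{A}\rceil,\qquad M=2DR_1,\qquad \Lambda=M^B,
$$
where $A$ is large in terms of $k$. Since $\log\Lambda\ll\log D$, \eqref{rho} gives $D\rho\gg D^{1/2}$, with a constant independent of $A$. By \eqref{col}, Cauchy's inequality and Lemma \ref{l2} with $Y=R_1T$,
$$
\sum_\gamma\Big|W\Big(\frac\gamma T\Big)\Big|\,|\omega(a,c)-1|\ll R_1^4T^2D^{-1/4}+\Lambda^{O(1)}T^{3/2}.
$$
The left side is thus at most $T^2/(4R)$ when $A$ is large and $T$ exceeds a large power of $R$.

Put $\sigma_r=\mat10r1$, $W_r(Z)=W(\sigma_r^{-1}Z)$ and $P^{(r)}(Z)=P(\sigma_r^{-1}Z)$. For $1\leq r\leq D$ the weight $W_r$ is $M$-tame, and the lower left entry of $\sigma_r\gamma$ is $ra+c$. Inserting $\omega$ into $\mathscr S(W,P)$, we obtain
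\begin{equation}\label{avg}
\frac1D\sum_{r=1}^D\Sigma_r\geq\frac{T^2}{4R},\qquad
\Sigma_r=\frac1\rho\sum_{L\in\mathcal L}\big|\mathscr S_L(W_r,P^{(r)})\big|.
\end{equation}

\subsection{Conclusion}

There are $O(R_1^2T^2/L)$ pairs $|a|,|c|\leq R_1T$ with $L\mid ra+c$. So \eqref{col}, applied to $W$, gives $\Sigma_r\ll R_1^4T^2$. By \eqref{avg} we have $\Sigma_r\geq T^2/(8R)$ for $\gg D/R_1^5$ values of $r$, and hence for at least $k+1$ values if $A$ is large. For each of them there is an $L\in\mathcal L$ with
$$
|\mathscr S_L(W_r,P^{(r)})|\geq \frac{T^2}{8RL}\geq\frac{T^2}{ML}.
$$
The coefficient of $b^k$ in $P^{(r)}$ is $P_k(vw^t)$ at $v=(1,-r)^t$, $w=(0,1)^t$. We apply Lemma \ref{l3} to these $k+1$ values of $r$, multiply the resulting integers $s$ together, and use Lagrange interpolation in $r$. The Vandermonde determinant is a nonzero integer of size at most $R^{O(1)}$. We find an integer $1\leq s_0\leq R^{O(1)}$ such that the coefficients of the binary form $v\mapsto s_0P_k(vw^t)$, with $w=(0,1)^t$, are within $R^{O(1)}T^{-k}$ of integers.

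Finally let $0\leq j\leq k$. The original sum is unchanged if we replace $W(Z)$ and $P(Z)$ by $W(Z\sigma_j)$ and $P(Z\sigma_j)$, and the new weight is $(k+1)R$-admissible. Since $(0,1)\sigma_j=(j,1)$, the same conclusion holds for $w=(j,1)^t$, with an integer $s_j$ in place of $s_0$. Interpolation in $j$ proves Proposition \ref{p1}.

\section{Proof of Lemma 1}

We use the effective equidistribution of horocycles on the modular surface. There are absolute constants $A_0,\delta_0>0$ such that
\begin{equation}\label{base}
\int_0^1F(gu(x)a(T))\dd x=\int_{SL_2(\Z)\backslash SL_2(\R)}F+O(|g|^{A_0}T^{-\delta_0})
\end{equation}
whenever $|F|\leq1$ and $F$ is $1$-Lipschitz. For smooth $F$, with a Sobolev norm in the error term, this follows from \cite[Theorem 1]{S13}, applied to the orbit of $ga(T)$ up to time $T^2$. The Lipschitz case follows by convolving $F$ with a bump function.

\subsection{Truncation and Fourier expansion}

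Put $h_x=gu(x)a(T)$, and let $f$ be a test function for which (i) fails. Write $f=f_0+f_1$, where $f_0(h)$ is the mean of $f(h,\cdot)$ over $V/V(\Z)$. Applying \eqref{base} to $f_0$, we get
$$
\Big|\int_0^1f_1(h_x,\xi)\dd x\Big|\geq\frac1{2R}.
$$
Let $K$ be a large constant multiple of $R$, and define functions on $SL_2(\R)$ by
$$
\Phi_0(h)=\min\big(1,\max(0,2-|h|/K)\big),\qquad
\Phi(h)=\frac{\Phi_0(h)}{\max\big(1,\sum_\gamma\Phi_0(\gamma h)\big)}.
$$
Put $\chi(h)=\sum_\gamma\Phi(\gamma h)$. These sums have at most $K^{O(1)}$ nonzero terms, so $\Phi$ and $\chi$ are $R^{O(1)}$-Lipschitz. We have $0\leq\chi\leq1$, and $\chi=1$ outside a neighbourhood of the cusp of measure $O(K^{-2})$.

Let $\beta:\R\to[0,1]$ be $K$-Lipschitz, supported in $[0,1]$ and equal to $1$ on $[1/K,1-1/K]$. By \eqref{base}, $\int_0^1(1-\beta(x)\chi(h_x))\dd x\leq1/(8R)$. Since $|f_1|\leq2$, it follows that
$$
\Big|\sum_\gamma\int_\R\beta(x)\Phi(\gamma h_x)f_1(\gamma h_x,\gamma\xi)\dd x\Big|\geq\frac1{4R}.
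$$
For $|h|\leq2K$, the function $f_1(h,\cdot)$ on the torus is $R^{O(1)}$-Lipschitz and has mean zero. It is therefore within $1/(8R)$ of a Fej\'er mean
$$
\sum_{0<|\mu|\leq R^{O(1)}}c_\mu(h)e(\mu(\cdot)),
$$
whose coefficients $c_\mu(h)$ are bounded and $R^{O(1)}$-Lipschitz in $h$. So there is a $\mu\neq0$ such that, with $\Psi=\Phi c_\mu$,
\begin{equation}\label{unf}
\Big|\sum_\gamma\mathfrak I(\gamma)e(\mu(\gamma\xi))\Big|\geq R^{-O(1)},\qquad
\mathfrak I(\gamma)=\int_\R\beta(x)\Psi(\gamma h_x)\dd x.
\end{equation}

\subsection{Computing the integral $\mathfrak I(\gamma)$}

Let $v_1,v_2$ be the columns of $\gamma g/T$, so that $\det(v_1,v_2)=T^{-2}$. Let $v_1^*$ be the vector orthogonal to $v_1$ with $\det(v_1,v_1^*)=1$, and put $x_0=-(v_1\cdot v_2)/(v_1\cdot v_1)$. Then $v_2=-x_0v_1+T^{-2}v_1^*$. For $x=x_0+y/T^2$, the matrix $\gamma h_x$ has columns $v_1$ and $yv_1+v_1^*$. On the support of $\Psi$ we have $R^{-O(1)}\leq|v_1|\leq R^{O(1)}$ and $|y|\leq R^{O(1)}$. Therefore
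$$
\mathfrak I(\gamma)=\frac{\beta(x_0)}{T^2}\int_\R\Psi\big((v_1,\,yv_1+v_1^*)\big)\dd y+O(R^{O(1)}T^{-4}).
$$
Both $\mathfrak I(\gamma)$ and the main term vanish unless $|\gamma|\leq R^{O(1)}T$. There are at most $R^{O(1)}T^2$ such $\gamma$, so the error term is negligible in \eqref{unf}.

The main term, multiplied by $T^2$, is defined for any real matrix $Z$ in place of $\gamma/T$, with the value zero when $v_1=0$. On a ball $|Z|\leq R^{O(1)}$ it is bounded by $R^{O(1)}$ and is $R^{O(1)}$-Lipschitz. We multiply it by a Lipschitz cutoff in $|Z|$ which equals $1$ at all the relevant $\gamma/T$, and divide by a power of $R$. This gives the weight $W$ of Lemma \ref{l1}.

\section{Proof of Lemma 2}

Opening the square gives $\Lambda^{O(1)}$ terms. Each is a constant of size at most $\Lambda^{O(1)}$ times the indicator function of a congruence condition to a modulus at most $\Lambda^{O(1)}$. Hence the sum equals
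$$
4Y^2\,\E|\omega(a,c)-1|^2+O(\Lambda^{O(1)}Y),
$$
where $a$ and $c$ are now independent and uniformly distributed modulo the product of all primes in $(\Lambda,2^{2k}\Lambda]$.

Put $\nu(c)=\#\{L\in\mathcal L:L\mid c\}$. Then $\omega(a,c)=(D\rho)^{-1}\sum_r\nu(ra+c)$ and $\E\nu=\rho$. For distinct $r,r'\leq D$, the difference $r-r'$ is invertible modulo every prime exceeding $\Lambda$. So $ra+c$ and $r'a+c$ are independent and uniformly distributed, and
$$
\E|\omega-1|^2\leq\frac{\E\nu^2}{D\rho^2}.
$$
Now $\nu=\nu_1\cdots\nu_{2k}$, where $\nu_i$ counts the prime divisors in $(2^{i-1}\Lambda,2^i\Lambda]$, and the $\nu_i$ are independent. With $\rho_i=\E\nu_i\ll1$ we have $\E\nu_i^2\leq\rho_i+\rho_i^2\ll\rho_i$. Thus $\E\nu^2\ll\rho$, and Lemma \ref{l2} follows.

\section{Exponential sums over modular hyperbolas}

In this section we prove Lemma \ref{l3}. We quote Weyl's inequality in the form given in \cite[Lemma 4.4]{GT}.

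\begin{lemma}\label{l4}
Let $p$ be a real polynomial of degree at most $k$ in which $t^k$ has the coefficient $\vartheta$, and let $0<\eta<1/2$. Suppose that $|\sum_{j\in I}e(p(j))|\geq\eta N$, where $I$ is a set of $N$ consecutive integers. Then $\|s\vartheta\|\leq\eta^{-O(1)}N^{-k}$ for some integer $1\leq s\leq\eta^{-O(1)}$.
\end{lemma}

Put $n=2k$. We may assume that $T$ exceeds any fixed power of $\Lambda$. Until the last paragraph of the section, all implied constants are independent of $B$.

\subsection{Fixing the modulus}

Let $S(c)$ be the part of $\mathscr S(W,P)$ with a given lower left entry $c$. It vanishes for $|c|>MT$, and $|S(c)|\leq9M^3T$ by \eqref{col}. With $Q=MT/L$, the hypothesis reads
$$
\Big|\sum_{|q|\leq Q}S(qL)\Big|\geq\frac{QT}{M^2}.
$$
So $|S(qL)|\geq T/(6M^2)$ for at least $Q/(18M^5)$ integers $|q|\leq Q$. We discard those with $|q|<Q/(200M^5)$, and also the $O(Q/\Lambda)$ values with $(q,L)>1$. If $B$ is large, there remains a set $\mathcal Q$ of at least $Q/(40M^5)$ integers.

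Fix $q\in\mathcal Q$ and put $c=qL$, so that $M^{-O(1)}T\leq|c|\leq MT$. We parametrize $\gamma$ by $z=(x,y)=(a/c,d/c)$, that is,
$$
\gamma=\begin{pmatrix}cx&cxy-1/c\\ c&cy\end{pmatrix}.
$$
Then $W(\gamma/T)=U(z)$, where $U$ is an $M^{O(1)}$-Lipschitz function on $\R^2$, bounded by $1$ and supported in $|z|\leq M^{O(1)}$. Also $P(\gamma)=\Pi(z)$, where
\begin{equation}\label{top}
\Pi(z)=\theta c^kx^ky^k+(\text{terms of total degree less than }n).
\end{equation}
Indeed, a monomial of degree at most $k$ which contains $b$ to the power $j$ has degree at most $k+j$ in $z$.

Every $z\in c^{-1}\Z^2$ can be written uniquely as
\begin{equation}\label{crt}
z=z_0+\frac{z_1}{\ell_1}+\cdots+\frac{z_n}{\ell_n},\qquad z_0\in q^{-1}\Z^2,\quad z_i\in\{0,\dots,\ell_i-1\}^2.
\end{equation}
Here $(a,d)\equiv(c/\ell_i)z_i\pmod{\ell_i}$ and $(a,d)\equiv cz_0\pmod q$. So the congruence $ad\equiv1\pmod c$ splits into separate conditions on $z_0,\dots,z_n$. The condition on $z_0$ leaves at most $|q|$ classes modulo $\Z^2$. For $i\geq1$ the condition is that $z_i$ lies in
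$$
\mathcal H_i=\big\{(x,y)\in\{0,\dots,\ell_i-1\}^2:\ (c/\ell_i)^2xy\equiv1\ (\mathrm{mod}\ \ell_i)\big\}.
$$
This set has $\ell_i-1$ elements, and it depends on $q$ only modulo $L$.

\subsection{Differencing}

At most $M^{O(1)}|q|$ values of $z_0$ contribute to $S(c)$. For one of them, with $z$ as in \eqref{crt},
$$
\big|\E_{z_1\in\mathcal H_1,\dots,z_n\in\mathcal H_n}U(z)e(\Pi(z))\big|\geq M^{-O(1)}.
$$
Divide $[0,1)^2$ into $M^{O(1)}$ squares, so small that $U(z)$ varies by less than half of this lower bound when each $z_i/\ell_i$ stays in one square. By the pigeonhole principle there are subsets $\mathcal A_i\subset\mathcal H_i$ with
$$
\Big|\E_{z_1,\dots,z_n}\,e(\Pi(z))\prod_{i=1}^n\mathbf 1_{\mathcal A_i}(z_i)\Big|\geq M^{-O(1)}.
$$
We now apply Cauchy's inequality once in each of the $n\geq2$ variables, that is, Gowers' box norm inequality. It removes the indicator functions and bounds the $2^n$-th power of the left side by
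$$
\mathfrak E(q)=\E\,e\Big(\sum_{\epsilon\in\{0,1\}^n}(-1)^{\epsilon_1+\cdots+\epsilon_n}\,\Pi\Big(z_0+\sum_{i=1}^n\frac{z_i^{(\epsilon_i)}}{\ell_i}\Big)\Big),
$$
where $z_i^{(0)},z_i^{(1)}$ run independently over $\mathcal H_i$. Put $h_i=(h_{i1},h_{i2})=z_i^{(0)}-z_i^{(1)}$. The $n$-fold difference removes the lower order terms in \eqref{top}, and we get
\begin{equation}\label{box}
\mathfrak E(q)=\E\,e\big(\theta\,(k!)^2L^{k-1}\mathfrak B(h)\,q^k\big),\qquad
\mathfrak B(h)=\sum_{\substack{S\subset\{1,\dots,n\}\\ \#S=k}}\ \prod_{i\in S}h_{i1}\prod_{i\notin S}h_{i2}.
\end{equation}

We use \eqref{box} to define $\mathfrak E(q)$ for all $q$ coprime to $L$. It is always nonnegative, being a power of a box norm, and it is at least $M^{-O(1)}$ for $q\in\mathcal Q$. Choose a reduced class $q_0$ modulo $L$ in which $\mathcal Q$ has relative density at least $M^{-O(1)}$. The distribution of $h$ is the same for all $q$ in this class. Hence
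\begin{equation}\label{swap}
\E_h\Big|\,\E_{|q|\leq Q,\ q\equiv q_0\,(\mathrm{mod}\,L)}\,e\big(\theta\,(k!)^2L^{k-1}\mathfrak B(h)\,q^k\big)\Big|\geq\eta,
\end{equation}
where $\eta=M^{-C_1}$ and $C_1\geq1$ depends only on $k$.

\subsection{The sum over $q$}

We claim that $\mathfrak B(h)=0$ with probability $O(1/\Lambda)$. The event $h_i=0$ has probability $1/(\ell_i-1)$. A nonzero value of $h_i$ is nonzero modulo $\ell_i$. If $(x,y)$ and $(x,y)+h_i$ both lie in $\mathcal H_i$, then
$$
h_{i2}x+h_{i1}y+h_{i1}h_{i2}\equiv0\pmod{\ell_i},
$$
and this line meets the hyperbola in at most two points. So each nonzero value of $h_i$ has probability $O(\Lambda^{-2})$. The $h_i$ are independent, and $\mathfrak B$ is a nonzero polynomial in $2n$ variables of size $O(\Lambda)$. It has $O(\Lambda^{2n-1})$ integer zeros in this range, which proves the claim.

Now fix $B$ so large that this probability is at most $\eta/2$. By \eqref{swap} there is an integer $\mathfrak b\neq0$ with $\mathfrak b\ll L$ for which the inner average, with $\mathfrak B(h)=\mathfrak b$, has modulus at least $\eta/2$. Write $q=q_0+Lj$. Then $j$ runs over $\gg T/L^2$ consecutive integers, and the coefficient of $j^k$ in the phase is $\theta(k!)^2L^{2k-1}\mathfrak b$. Since $L\leq M^{O(1)}$, Lemma \ref{l4} completes the proof of Lemma \ref{l3}.

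\section{Proof of Theorem 2}

Implied constants in this section may also depend on $A$. For $p\in V_k$, viewed as a polynomial in $t$,
\begin{equation}\label{act}
\big((u(x)a(T))^{-1}p\big)(t)=T^kp\Big(x+\frac t{T^2}\Big)=\sum_{j=0}^kT^{k-2j}\,\frac{p^{(j)}(x)}{j!}\,t^j.
\end{equation}
The distance between $(h,\zeta)$ and $(h,\zeta')$ is $O(|h^{-1}(\zeta-\zeta')|)$.

Let $T$ and $R$ be large. Put $S=\lceil T\rceil^{1/2}$ and divide $[0,1]$ into intervals $I=[x_0,x_0+S^{-2}]$. For $x\in I$, the $j$-th derivative of the polynomial $\xi_\psi(x)-\xi_\psi(x_0)$ at $t=x$ is $O(T^{j-k-1})$. By \eqref{act}, we may replace $\xi_\psi(x)$ by $\xi_\psi(x_0)$ on $I$ with an error $O(1/T)$. Choose $\gamma_I$ so that $g_I=\gamma_Iu(x_0)a(S)$ has minimal norm. The mean over $I$ then becomes
\begin{equation}\label{piece}
\int_0^1f\big(g_Iu(x)a(T/S),\gamma_I\xi_\psi(x_0)\big)\dd x.
\end{equation}

Suppose first that $|g_I|>R$. By reduction theory, the lattice of row vectors $\Z^2u(x_0)a(S)$ contains a nonzero vector $(c/S,S(cx_0+d))$ of length $O(1/R)$. Thus $0<|c|\ll S/R$, and $\|cx\|\ll1/(RS)$ throughout $I$. The intervals of this kind have total length $O(R^{-2})$.

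Suppose next that $|g_I|\leq R$ and that \eqref{piece} differs from $\int_Xf$ by more than $1/R$. Theorem \ref{t1} gives an integer $0<|m|\leq R^C$ and $p\in V_k(\Z)$ with
$$
\big|\gamma_I\big(m\xi_\psi(x_0)-p\big)\big|\leq R^C(S/T)^k.
$$
Put $\phi=m\psi-p$. Applying $g_I^{-1}$ and using \eqref{act} with $S$ in place of $T$, we get
$$
\phi^{(j)}(x_0)\ll R^{C+k}T^{j-k}\qquad(0\leq j\leq k).
$$
Moreover $1\ll|\phi^{(k+1)}|\ll R^C$ on $[0,1]$. Taylor's formula gives
$$
\phi\ll R^{C+k}\ \text{ on }[0,1],\qquad \phi\ll R^{C+k}T^{-k}\ \text{ on }I.
$$
For a given $m$, the first bound shows that any two possible $p$ differ by a polynomial with integer coefficients of size $O(R^{C+k})$. So at most $R^{O(1)}$ functions $\phi$ arise from all the intervals $I$. For each of them, the lower bound for $\phi^{(k+1)}$ gives the standard sublevel estimate
$$
\operatorname{meas}\{x\in[0,1]:|\phi(x)|\leq\varepsilon\}\ll\varepsilon^{1/(k+1)}.
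$$
By the second bound, the intervals of this kind have total length $O(R^{O(1)}T^{-1/2})$.

The total error is therefore $O(R^{-1}+R^{O(1)}T^{-1/2})$, where the exponent depends only on $k$. Taking $R$ to be a small power of $T$ proves Theorem \ref{t2}.

\section{Proof of Corollary 1}

Write $\kappa=r/s$ with positive integers $r,s$, and put $\lambda=4rs$. Implied constants may now depend on $\kappa$, and we may assume that $N$ is large. We use Theorem \ref{t2} with $k=2$ and
$$
\psi(t)=\frac{t^3}3-\frac{\eta}{3r\lambda}.
$$
Since $\psi'''=2$, the error term is uniform in $\eta$. We may assume that $\delta=\delta(2)\leq1$. Put $\varepsilon=T^{-\delta/15}$, and choose $T$ so that $\lambda\varepsilon^2T^4=N/2$.

The point $x_*=\Gamma(1,\varepsilon t^2)$ lies in a fixed compact subset of $X$, which has dimension $6$. So the test function $\max(0,\varepsilon^2-\operatorname{dist}(\cdot,x_*))$ has integral $\gg\varepsilon^{14}$. By Theorem \ref{t2}, the curve passes within $\varepsilon^2$ of $x_*$. Hence there are $x\in[0,1]$ and $p=p_2t^2+p_1t+p_0\in V_2(\Z)$ with
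$$
(u(x)a(T))^{-1}\big(\xi_\psi(x)+p\big)=\varepsilon t^2+O(\varepsilon^2).
$$
Put $\phi=\psi+p$ and $t_0=\phi''(x)/2=x+p_2$. By \eqref{act},
\begin{equation}\label{near}
\phi(x)\ll\varepsilon^2T^{-2},\qquad \phi'(x)\ll\varepsilon^2,\qquad t_0=(1+O(\varepsilon))\,\varepsilon T^2.
\end{equation}
A direct expansion gives
$$
F(t):=3r\lambda\,\phi(t-p_2)+\eta=r\lambda t^3-3rnt+y,
$$
where $n=\lambda(p_2^2-p_1)$ and $y$ are integers. By \eqref{near} we have $F'(t_0)=3r(\lambda t_0^2-n)\ll\varepsilon^2$. So $1\leq n\leq N$, and $t_1=\sqrt{n/\lambda}$ satisfies $t_0-t_1\ll\varepsilon^2/t_0$. Since $2r\lambda t_1^3=\sqrt{\kappa n^3}$, we have the identity
$$
F(t)=y-\sqrt{\kappa n^3}+r\lambda(t-t_1)^2(t+2t_1).
$$
Taking $t=t_0$ and using \eqref{near} once more, we obtain
$$
\sqrt{\kappa n^3}+\eta-y\ll\frac{\varepsilon^2}{T^{2}}+\frac{\varepsilon^4}{t_0}\ll\varepsilon^3N^{-1/2}.
$$
As $T\gg N^{1/4}$, Corollary \ref{c1} follows with $\delta'=\delta/20$.

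\end{document}
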